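\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\newtheorem{thm}{Theorem}
\newtheorem*{rel}{Relative Version}
\newtheorem*{precise}{Theorem 2}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Negative curvature and concave boundary in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact connected manifold of dimension $\geq 4$ with nonempty boundary has a metric with negative curvature operator and strictly concave boundary. This extends a theorem of Hass from dimension three.
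\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a compact connected smooth manifold with nonempty boundary. We call a Riemannian metric \emph{negative} if its curvature operator is negative definite, so that in particular its sectional curvature is negative. Gromov's $h$-principle \cite{Gr} gives a negative metric on every such $M$, but says nothing about the shape of $\de M$. If the boundary is convex, then $M$ must be aspherical. This paper is about the opposite boundary condition.

\subsection*{Concave boundary}
We call $\de M$ \emph{concave} if its second fundamental form with respect to the inward normal is negative definite, as it is for the exterior of a round ball. The obvious examples are closed negatively curved manifolds with small balls removed. For surfaces, the Gauss--Bonnet formula forces $\chi(M)<0$. In 1994 Hass \cite{Ha} showed that in dimension three there is no topological restriction: even the $3$-ball has a negatively curved metric with concave boundary. As far as we know, the problem has remained open in every higher dimension, already for the ball. Our main result settles it.

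\begin{thm}\label{main}
For $n\geq 4$, every compact connected smooth $n$-manifold $M$ with $\de M\neq\varnothing$ has a negative metric with concave boundary.
\end{thm}

\begin{rel}
Let $M_0\subset\inte M$ be a compact codimension $0$ submanifold with $M\setminus M_0$ connected. The metric in Theorem \ref{main} can be chosen to extend any given negative metric on $M_0$.
\end{rel}

The extension theorems for negative curvature of Pigola and Veronelli \cite{PV} concern convex boundaries, and the recent ones of Wang and Zhu \cite{WZ} allow at most one concave direction. Concave negatively curved manifolds arise in Guedes Bonthonneau's work on Anosov extensions \cite{GB}. There the metric near the boundary must also be prescribed, which we do not do.

The proof rests on a local model, stated precisely in the next section.

\begin{thm}[rough statement]\label{model}
There are finitely many disjoint convex tubes around closed geodesics of the flat torus $\TT^n$, and an infinitesimal deformation of the flat metric, whose curvature is negative outside the tubes.
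\end{thm}

We call these tubes \emph{rods}. A very fine copy of the model lets us glue two negative metrics along a hypersurface, whatever their second fundamental forms, provided that the induced metrics nearly agree. All the positive curvature created by the gluing is confined to many thin convex needles. We then join the needles to each other and to $\de M$, keeping their union convex. Deleting this union does not change the diffeomorphism type of $M$.

Besides Gromov's $h$-principle we use the corrugations of Nash and Kuiper \cite{Na,Ku}. The oscillations in the proof of Theorem \ref{model} are also of convex integration type. Fading out a curvature perturbation with a flat convex profile is a device familiar from Lohkamp's work on Ricci curvature \cite{Lo}.

\subsection*{What remains rigid}
The curvature in Theorem \ref{main} cannot in general be made constant, and the metric cannot in general be prescribed near $\de M$. We explain this in Section \ref{last}, after some examples.

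\section{Proof of Theorem \ref{main}}

We split $M$ into a hyperbolic handlebody and its complement. The complement gets a negative metric from the $h$-principle, and the two metrics fit together except along one disc. We make them induce nearly the same metric on that disc, and glue them using the rods. The resulting needles run into the handlebody and spiral towards closed geodesics, where we use its fundamental group to join them two at a time. We prepare these steps separately and assemble them at the end.

For symmetric bilinear forms $a,b$ on $\R^n$, let $a\wedge b$ be the quadratic form on $\Lambda^2\R^n$ which is bilinear in $(a,b)$ and satisfies $\alpha^2\wedge\beta^2=(\alpha\wedge\beta)^2$ for covectors $\alpha,\beta$. It is nonnegative if $a$ and $b$ are. In coordinates, the curvature of a metric $g$, as a quadratic form on bivectors, is
\begin{equation}\label{rm}
\Rm(g)=\cL(g)+\mathcal Q_g(\de g,\de g).
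\end{equation}
Here $\mathcal Q_g$ is bilinear and depends smoothly on the matrix $g$, and $\cL$ is the linear operator with
\begin{equation}\label{lin}
\cL(fb)=-\tfrac12\Hess f\wedge b
\end{equation}
for functions $f$ and constant forms $b$. We use the following consequence of compactness.
\begin{itemize}
\item[$(*)$] If $q$ and $p\geq0$ are continuous families of quadratic forms over a compact set, and $q<0$ on the kernel of $p$, then $q-Kp<0$ for large $K$.
\end{itemize}

\subsection*{Building the rods}
Put $m=n-3$ and write points of $\R^n=\R^3\times\R^m$ as $(x,z)$, with $x=(x_0,x_1,x_2)$. Let $\TT^k=\R^k/\Z^k$. A \emph{null direction} is a primitive vector $T\in\Z^3$ with $T_0>0$ and $T_0^2=T_1^2+T_2^2$. There are infinitely many, and any three are linearly independent.

Let $g_T$ be the Euclidean form on $\R^n$ composed with the orthogonal projection along $T$. Call a symmetric tensor \emph{$T$-basic} if it is invariant under translation along $T$ and has $T$ in its kernel. By \eqref{lin}, if $h$ is $T$-basic then $T\wedge\R^n$ lies in the kernel of $\cL(h)$.

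A \emph{rod} is a set $A\times B\subset\TT^3\times\TT^m$, where $A$ is an embedded closed tube of some radius $r$ about a closed geodesic with null direction, and $B$ is a box, that is, a product of closed arcs.

\begin{precise}[precise statement]
There are finitely many disjoint rods and a smooth symmetric $2$-tensor $h$ on $\TT^n$ such that $\cL(h)<0$ outside the interiors of the rods.
\end{precise}

\begin{proof}
For a positive integer $Q$, let $A^Q$ be the closed $Qr$-neighborhood of the union of the $Q^{-1}\Z^3$-translates of the core of $A$. We call $A^Q\times B$ the \emph{$Q$-halo} of the rod. It is \emph{embedded} if $A^Q$ is a disjoint union of embedded tubes about the distinct translates. ``Off the rods'' will mean outside their interiors.

Let $E_j$ be the span of $\R^3$ and $\de_{z_1},\dots,\de_{z_j}$. We prove the following for $j=0,\dots,m$; the case $j=m$ gives the theorem.

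\smallskip
\emph{There are a finite set $\cD_j$ of null directions and a number $N_j$ such that, for every $Q$, there are finitely many rods with directions in $\cD_j$ and a tensor $h$ satisfying:}
\begin{itemize}
\item[(a)] \emph{the $Q$-halos are embedded and disjoint, and each slice $\TT^3\times\{z\}$ meets at most $N_j$ rods;}
\item[(b)] \emph{off the rods, $\cL(h)<0$ on $\Lambda^2E_j$;}
\item[(c)] \emph{in the $Q$-halos and off the rods, $\cL(h)<0$ on $\Lambda^2\R^n$.}
\end{itemize}

\smallskip
At step $j$ write $z=(z',z'')$ with $z''=(z_{j+1},\dots,z_m)$. Take a partition of unity on $\TT^1$ by two functions, each supported in the interior of an arc of length $3/4$. Taking products and evaluating at $\lambda z''$, for a large integer $\lambda$, gives a partition of unity $a_c(z'')$ indexed by $2^{m-j}$ \emph{colors} $c$. Each $a_c$ is supported in the interiors of disjoint boxes of side $3/(4\lambda)$, the \emph{boxes of color $c$}. If $j=m$ there is one color and $a_c=1$. The restriction of $\cL$ to $\Lambda^2E_j$ involves no derivatives in $z''$.

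In both the initial and the inductive step we first arrange (a) and (b). A correction common to both then gives (c).

\smallskip
\emph{The case $j=0$.} Choose three null directions $T$, and closed geodesics in these directions whose $Q^{-1}\Z^3$-orbits are disjoint. Each is the fiber over a point $p_T$ of the flat $2$-torus $\TT^3/\R T$. Choose discs $D_T$ about $p_T$ so small that the tubes over them have embedded, disjoint $Q$-halos. If $u$ is a function on this $2$-torus and $\omega_T$ is the area form, then $\cL(ug_T)=-\frac12(\Delta u)\,\omega_T^2$ on $\Lambda^2E_0$.

Let $G_T$ be a Green function with pole $p_T$ and $\Delta G_T=1$ elsewhere. Choose distinct points $p_{T,c}$ very close to $p_T$, one for each color. Interpolating between $G_T$ and its translate with pole $p_{T,c}$ gives a function $u_{T,c}$ which equals $G_T$ outside $D_T$ and has Laplacian at least $\frac12$ away from $p_{T,c}$. Choose $r$ so that the closed $Qr$-discs about the $p_{T,c}$ are disjoint and lie in $D_T$. Make $u_{T,c}$ smooth by changing it inside the $r$-disc.

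The rods are the products of the $r$-tube over $p_{T,c}$ with the boxes of color $c$. Then (a) holds with $N_0=3\cdot2^m$. The tensor $h=\sum_{T,c}a_cu_{T,c}\,g_T$ satisfies $\cL(h)\leq-\frac14\sum_T\omega_T^2<0$ on $\Lambda^2E_0$ off the rods, which is (b). Fix a color $c_0$ and put $h^0=\sum_Tu_{T,c_0}g_T$. Then $h-h^0$ is $T$-basic near each halo of direction $T$.

\smallskip
\emph{From $j-1$ to $j$.} Form $\cD_j$ by adding $N_{j-1}+2$ new directions to $\cD_{j-1}$. Let $d$ be a common multiple of the determinants of all triples of distinct elements of $\cD_j$.

Suppose that $A$ has core $x_*+\R T$, with $T\in\cD_{j-1}$, and that the lines through $x$ in two new directions $T',T''$ both meet $A^Q$. Write $x-x_*=\alpha T+\alpha'T'+\alpha''T''$. Both $\det(T,T',x-x_*)$ and $\det(T,T'',x-x_*)$ are within $O(Qr)$ of $Q^{-1}\Z$. Hence $\alpha'$ and $\alpha''$ are within $O(Qr)$ of $(Qd)^{-1}\Z$. The constants depend only on $\cD_j$, so $x\in A^{qQ}$ for some multiple $q$ of $d$ depending only on $\cD_j$.

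Apply the inductive hypothesis with $qQ$ in place of $Q$, obtaining \emph{old} rods and a tensor $\bar h$. Let $Z$ be the compact set of points off the old rods at which $\cL(\bar h)$ is not negative definite. By (c), it misses the $qQ$-halos. So at a point of $Z$, the $Q$-halo of each old rod obstructs at most one new direction. By (a), the point lies on closed geodesics in two different new directions which miss all the old $Q$-halos.

By compactness there are finitely many rods $A_i\times B_i$, with new directions $T_i$, whose $Q$-halos are embedded and miss the old $Q$-halos, and $T_i$-invariant functions $\mu_i\geq0$ supported in their interiors, such that
\[
b=\sum\nolimits_i\mu_i\,g_{T_i}
\]
is positive definite on $Z$. These auxiliary rods may meet each other. Put $t=z_j$. At points of $Z$, the restriction of $dt^2\wedge b$ to $\Lambda^2E_j$ has kernel $\Lambda^2E_{j-1}$. By $(*)$ we can scale the $\mu_i$ so that
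\begin{equation}\label{target}
\cL(\bar h)-\tfrac12\,dt^2\wedge b<0\quad\text{on $\Lambda^2E_j$, off the old rods.}
\end{equation}

Choose disjoint closed intervals $J_i\subset(0,1)$, and smooth $1$-periodic functions $\psi_i$ with $\psi_i''=1$ outside $J_i+\Z$. Choose disjoint closed intervals $J_{i,c}\subset\inte J_i$. Continue the two parabolic arcs of $\psi_i$ up to $J_{i,c}$ and join them there. This gives smooth periodic functions $\psi_{i,c}$, equal to $\psi_i$ outside $J_i+\Z$, with $\psi_{i,c}''=1$ outside $J_{i,c}+\Z$. For a large integer $1/\delta$, put
\[
h=\bar h+\delta^2\sum_{i,c}a_c\,\mu_i\,\psi_{i,c}(t/\delta)\,g_{T_i},
\qquad
h^0=\bar h+\delta^2\sum_i\mu_i\,\psi_i(t/\delta)\,g_{T_i}.
\]
The \emph{new} rods are all the sets $A_i\times B$ with $B\subset B_i$, where the first $j-1$ sides of $B$ are those of $B_i$, the $j$th side is a component of $\delta(J_{i,c}+\Z)$, and the remaining sides form a box of color $c$. Each slice meets at most one new rod. So the old and new rods satisfy (a), with $N_j=N_{j-1}+1$.

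Let $\delta$ be small and $\lambda$ large. Off the new rods, $\psi_{i,c}''(t/\delta)=1$ whenever $a_c\mu_i\neq0$. There the restriction of $\cL(h)$ to $\Lambda^2E_j$ differs from the form in \eqref{target} by $O(\delta)$, uniformly in $\lambda$. Fix $\delta$ so that (b) holds. Property (c) persists on the old $Q$-halos, since $h=\bar h$ near them. Since the $J_i$ are disjoint, $h-h^0$ is $T_i$-basic near each new halo with index $i$.

\smallskip
\emph{The correction.} It remains to obtain (c) on the new halos (on all halos if $j=0$). If $j=m$ this follows from (b), so let $j<m$. The negative upper bound in (b) and the tensor $h^0$ are independent of $\lambda$.

Let $z''_\rho$ be the center of the colored box of a new rod $\rho$. Choose cutoffs $\chi_\rho$ equal to $1$ near the halos, with disjoint supports missing the old halos. They can be taken of the form $\chi'(x,z')\chi''(\lambda(z''-z_\rho''))$, with $\chi',\chi''$ from a finite list independent of $\lambda$. First add to $h$ the tensor
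\[
k=\eta\sum\nolimits_\rho\chi_\rho\,\lambda^2|z''-z''_\rho|^2\,dx_0^2 .
\]
On $\Lambda^2E_j$ we have $\cL(k)=O(\eta)$, uniformly in $\lambda$. Fix $\eta>0$ so that (b) survives. Consider a point off the rods in a new halo of direction $T$. For $\omega\in\Lambda^2E_j$ and $v\perp E_j$, the fact that $h-h^0$ is $T$-basic gives
\[
\cL(h+k)(\omega+T\wedge v)\leq-c_1|\omega|^2+C|\omega||v|+C|v|^2-\eta\lambda^2|v|^2,
\]
with $c_1,C>0$ independent of $\lambda$. Fix $\lambda$ so large that the right side is negative definite.

Finally add $K\sum_\rho\chi_\rho f_\rho\,|dz''|^2$. Here, near each component of the halo, $f_\rho$ is the squared Euclidean distance to the central geodesic of that component. This does not change $\cL$ on $\Lambda^2E_j$ anywhere. On the halo it adds $-Kg_T\wedge|dz''|^2$, whose kernel is $\Lambda^2E_j\oplus(T\wedge E_j^\perp)$. By $(*)$, property (c) holds for large $K$.
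\end{proof}

From now on $\cD$ is the finite set of directions of these rods.

\subsection*{Using rods to glue negative metrics}
A \emph{needle} is a convex domain in $\R^n$, with smooth boundary, of the form $K+\R_{\geq0}T$ with $K$ compact and convex and $T\in\cD$. Put $x'=(x_1,x_2,z)$. Let $F$ be a smooth function on $\{|x'|\leq2\}$ with $|dF|<1$, and put
\[
t=x_0-F(x'),\qquad U_\tau=\{|x'|\leq2,\ |t|\leq\tau\}.
\]
Then $dt(T)>0$ for every null direction $T$.

\begin{lemma}\label{wall}
Let $g_0$ be a negative metric near $U_0$. There is $\eps>0$ with the following property. Suppose that $g_0$ is defined on $U_\tau$, with $\tau>0$, and that $g_1$ is a negative metric on $U_\tau$ with $g_1=g_0$ for $|x'|\geq1$ and $|g_1-g_0|\leq\eps$ on $U_0$. Then there are a metric $g$ on $U_\tau$ and finitely many disjoint needles $K_i+\R_{\geq0}T_i$ such that:
\begin{enumerate}
\item $K_i\subset\inte U_\tau$, and the needles meet $\de U_\tau$ only where $t>0$;
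\item $g=g_1$ near $t=-\tau$, and $g=g_0$ near the rest of $\de U_\tau$;
\item $g$ is negative outside the interiors of the needles;
\item on $\supp(g-g_0)$, the boundaries of the needles have positive definite second fundamental form for $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the rods and the tensor $h$ of Theorem \ref{model} to $\R^n$, and scale so that $\cL(h)\leq-1$ off the rods. For small $\ell$, use the coordinates $y=(x,z)/\ell$ and multiply all metrics by $\ell^{-2}$, which leaves their matrices unchanged. The rods and $h$ are placed in the coordinates $y$, and all derivatives are taken in $y$. Constants called $C$ do not depend on $g_1$ or $\ell$. Those implied by $O(\cdot)$ may depend on $g_1$, but not on $\ell$, which is chosen last.

Let $\chi(\sigma)=\exp(-1/(1-\sigma^2))$ for $|\sigma|<1$, and $\chi=0$ otherwise. Let $\zeta(x')$ be the fourth power of a cutoff which equals $1$ for $|x'|\leq1$ and is supported in $|x'|<3/2$. Put $\sigma=t/(L\ell)$ and $\mu=\zeta\chi(\sigma)$, with $L$ to be chosen. Let $\nu$ be the covector $L\,d\sigma$, and let $\omega_\nu$ be its contraction with a bivector $\omega$. Since $\zeta$ and $\chi$ are fourth powers of smooth functions, \eqref{lin} gives, off the rods and for $|\omega|=1$,
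\[
\cL(\mu h)(\omega)\leq\zeta\Big[-\chi+\frac{C|\chi'|}{L}|\omega_\nu|-\frac{\chi''}{2L^2}h(\omega_\nu,\omega_\nu)\Big]+O(e),
\qquad e=\ell\mu^{3/4}+\ell^2\mu^{1/2}.
\]
This $C$ depends only on $\de h$. Add a constant tensor to $h$ so that $h\geq2C^2$. Near $\sigma=\pm1$ we have $\chi''\geq\chi'^2/(2\chi)$, so there the bracket is at most $-\chi/2$. Fix $L$ so large that the same holds on the rest of $(-1,1)$. Then
\begin{equation}\label{fade}
\cL(\mu h)\leq-\mu/2+O(e)\quad\text{off the rods.}
\end{equation}
By Young's inequality, $e\leq\kappa\mu+O(\ell^4)$ for every fixed $\kappa>0$.

Let $\vartheta(\sigma)$ be a cutoff equal to $1$ for $\sigma\leq-\frac12$ and to $0$ for $\sigma\geq\frac12$. Put
\[
\hat g=g_0+\vartheta(\sigma)(g_1-g_0),\qquad g=\hat g+A\eps\mu h .
\]
Where $|\sigma|\leq\frac12$ and $|x'|\leq1$, the first two derivatives of $\hat g$ are bounded by $C\eps+O(\ell)$. There \eqref{rm} and \eqref{fade} give, off the rods,
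\[
\Rm(g)\leq-\tfrac12A\eps\chi(\tfrac12)+C\eps+C(A+1)^2\eps^2+O(\ell).
\]
Elsewhere $\hat g$ is $g_0$ or $g_1$, so $\de\hat g=O(\ell)$ and $\Rm(\hat g)\leq-c\ell^2$, with $c>0$ depending on $g_1$. Since $|\de(\mu h)|\leq C\mu^{3/4}$, we get there, off the rods,
\[
\Rm(g)\leq-c\ell^2-\tfrac12A\eps\mu+CA^2\eps^2\mu+O(e).
\]
Choose $A$ large and then $\eps$ small, both independently of $g_1$. For small $\ell$ both bounds are negative. So $g$ is negative except where the rods meet $\supp\mu$.

Enlarge the lifted rods slightly to a periodic family of disjoint cylinders $\{\varrho\leq0\}$. Here each $\varrho$ is smooth, invariant along the direction $T$ of its rod, has positive definite Hessian on $T^\perp$, and is less than $-1$ on the rod. Keep the cylinders which meet $\supp\mu$. On each let $s$ be the coordinate $y_0$, translated to vanish at a point of $\supp\mu$ in the cylinder. Since $dt(T)>0$, there is $s_0$, independent of $\ell$ and $g_1$, such that on the cylinder $s\geq s_0$ implies $\sigma>1$ and $s\leq-s_0$ implies $\sigma<-1$.

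Fix a smooth function $b(s)$ with $b=0$ for $s\geq2s_0$, with $b''>0$ for $s<2s_0$, and with $b(-s_0)<1$. Our needles are the sets $\{\varrho+b(s)\leq0\}$. They satisfy (1) and (3) for small $\ell$, and (2) is clear. Their boundaries meet $\supp(g-g_0)$ only where $s\leq s_0$. Up to translation, these portions come from a fixed finite list of compact hypersurfaces with positive definite Euclidean second fundamental form. The Christoffel symbols of $g$ are bounded by $C(A+1)\eps+O(\ell)$, so (4) holds if $\eps$ was chosen small enough.
\end{proof}

To meet the hypothesis of Lemma \ref{wall} we use one stage of the Nash--Kuiper construction. We recall the argument, since we need embeddings and compact supports.

\begin{lemma}[\cite{Na,Ku}]\label{nash}
Let $D$ be an embedded open disc of codimension one in a Riemannian manifold, with induced metric $\gamma$. Let $b\geq0$ be a smooth symmetric tensor with compact support in $D$. There is a $C^0$-small, compactly supported isotopy after which the induced metric is as $C^0$-close to $\gamma+b$ as we wish.
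\end{lemma}

\begin{proof}
Approximate $b$ by a finite sum of terms $a^2d\psi^2$, with $a$ compactly supported and $\psi$ linear in coordinates on $D$. We add these one at a time. By splitting each into many equal parts we may assume that $\alpha=a|\nabla\psi|$ is small; it stays small, since up to small errors the induced metric only increases.

Kuiper's corrugation (see \cite{CDS}) is a pair of smooth functions $\Gamma_1,\Gamma_2$ of $(\alpha,\tau)$, periodic in $\tau$ and zero for $\alpha=0$, with $(1+\de_\tau\Gamma_1)^2+(\de_\tau\Gamma_2)^2=1+\alpha^2$. In Fermi coordinates about the current hypersurface, the map
\[
p\longmapsto\Big(p+\frac{\Gamma_1(\alpha,\lambda\psi)}{\lambda|\nabla\psi|^2}\nabla\psi,\ \frac{\Gamma_2(\alpha,\lambda\psi)}{\lambda|\nabla\psi|}\Big)
\]
adds $a^2d\psi^2+O(1/\lambda)$ to the induced metric. For large $\lambda$ its first component is $C^1$-close to the identity. So its image is a graph over the current hypersurface, and the map is isotopic to the inclusion.
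\end{proof}

\subsection*{A hyperbolic manifold to receive the needles}
Regard $\HH^n$ as the hyperboloid in $\R^{2,1}\times\R^{n-2}$, with points $(u,w)$, and write $w=(w',w_*)\in\R^m\times\R$. We call $|w|$ the \emph{height}. It equals $\sinh r$, where $r$ is the distance to $\HH^2=\{w=0\}$. The group $SO_0(2,1)$ acts on $u$ and preserves $w$. The projective chart $(x,z)=(u,w')/w_*$ identifies the half-space $\{w_*>0\}$ with
\[
\Omega=\{x_0>\sqrt{1+|x'|^2}\,\}\subset\R^n .
\]
Geodesics are straight in this chart. A null direction $T$ is an ideal point of $\HH^2$, and $p+\R_{\geq0}T$ is the geodesic ray from $p$ to $T$. Along this ray $z$ is constant and the height decreases to $0$.

We also use horospherical coordinates $(y,s)\in\R^{n-1}\times\R$ centered at an ideal point of $\HH^2$, placed at $s=+\infty$. Writing $y=(y_1,y^\perp)$, the metric is $ds^2+e^{-2s}|dy|^2$, and $w=e^{-s}y^\perp$.

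Fix a closed horoball $O$ which, together with a larger concentric one, is a bounded subset of $\Omega\cap\{|z|>3\}$ in the chart. Let $\cK=\Omega\cap\{x_0\leq R\}$, with $R\geq10$ so large that $\cK$ contains both, and put $\cR=\bigcup_{T\in\cD}(\cK+\R_{\geq0}T)$.

Choose half-spaces $P_T$ with disjoint closures and with boundaries orthogonal to $\HH^2$, so that $P_T$ is a neighborhood of $T$ and misses $\cK+\R_{\geq0}T'$ for $T'\neq T$. In horospherical coordinates centered at $T$, the coordinate $y$ is bounded on $Z_T=\cR\cup(\HH^n\setminus P_T)$. Let $\gamma_T\in SO_0(2,1)$ act on $y$ as a dilation, with very large ratio, about a distant point of the $y_1$-axis. Its attracting fixed point is $T$. For $k\neq0$ and $T'\neq T$,
\[
\gamma_T^kZ_T\cap Z_T=\varnothing,\qquad\text{and hence}\qquad\gamma_T^kZ_T\subset P_T\subset Z_{T'}.
\]
By ping-pong, the $\gamma_T$ freely generate a Fuchsian Schottky group $\Gamma$, and every nontrivial element moves $\cR$ off itself. The axis of $\gamma_T$ misses the sets $\gamma_T^kZ_T$, $k\in\Z$, whose union contains all other translates of the axes. So the axes project to disjoint simple closed geodesics.

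Put $S=\HH^2/\Gamma$ and $Y=\HH^n/\Gamma=S\times\R^{n-2}$, the second coordinate being $w$. The set $\cR$ embeds in $Y$. Its projection to $\HH^2$ stays a bounded distance from the axes. We may therefore fix a compact convex neighborhood $S_0$ of the convex core of $S$ such that $\cR$ lies over a compact subset of $\inte S_0$.

\subsection*{Joining the needles}
Fix $H>0$ less than the infimum of the height on $\cK$. Call a metric on $Y$ \emph{admissible} if it is negative, and equals the hyperbolic metric outside a compact subset of $\inte S_0\times\{0<|w|<H/2\}$. Its lift makes $\HH^n$ a Hadamard manifold, in which closed connected locally convex sets are convex. Put $C_0=O+\R_{\geq0}T$, for some $T\in\cD$.

\begin{lemma}\label{join}
Let $C_i=K_i+\R_{\geq0}T_i$, $1\leq i\leq k$, be disjoint needles with $K_i\subset\cK\cap\{|z|\leq2\}$, where $k\geq1$, and let $\eta_0>0$. There are an admissible metric and a set $C\subset\HH^n$, convex for the lifted metric, such that:
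\begin{enumerate}
\item $C$ projects injectively into $\inte S_0\times\R^{n-2}$;
\item $C$ is the union of a compact set and a closed horoball concentric with $O$;
\item at heights $\geq H$, the image of $C$ is the union of the images of closed neighborhoods of $C_0,\dots,C_k$, with radii in $(0,\eta_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{tail} is a subset of $\Omega$ of the form $K\times[s_0,\infty)$, in horospherical coordinates centered at a point of $\Gamma\cD$, with $K$ a compact convex body. Given an admissible metric, a \emph{spike} is a closed convex subset of $\Omega$, lying over $\inte S_0$, which is the union of a compact set, a tail, and possibly a translate of a horoball concentric with $O$ and close to it. A \emph{system} is a finite family of spikes which project injectively and disjointly to $Y$.

The sets $C_0,\dots,C_k$ form a system for the hyperbolic metric. We reduce the number of spikes using two operations. Both take place at arbitrarily small heights, except that the second also replaces two spikes by arbitrarily small neighborhoods of them.

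\smallskip
\emph{Thinning a tail.} We shrink the cross-section $K$ of a tail, by any prescribed factor, towards any of its interior points.

Far out, every tail projects into a thin tube about one of our disjoint closed geodesics. Tails in the same tube can be lifted to have the same center, since no generator of $\Gamma$ is conjugate to the inverse of a generator. Their cross-sections, together with all their images under the cyclic group of dilations, are then disjoint. This is an open condition. So for a small neighborhood $K'$ of $K$ and large $s_0$, the set $K'\times[s_0,\infty)$ is hyperbolic, embeds in $Y$, and meets the system only in the given tail.

Translate $y$ so that the chosen point is $0$. Let $f(y)$ have compact support in $\inte K'$ and equal $-|y|^2/2$ near $K$. Let $\kappa(s)\geq0$ have compact support in $(s_0,\infty)$. On $K'\times[s_0,\infty)$ use the metric
\[
ds^2+e^{-2s}\,|dy-\kappa\nabla f\,ds|^2 .
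\]
The level sets of $s$ are flat and equidistant. They have unit normal $\nu=\de_s+\kappa\nabla f$ and shape operator $\mathsf A=-I+\kappa\Hess f$. By the Codazzi equation, the mixed curvature terms vanish. By the Gauss and Riccati equations, the other two blocks of the curvature operator are $-\Lambda^2\mathsf A$ and
\[
-\mathsf A^2-\nabla_\nu\mathsf A=-\mathsf A^2-\kappa'\Hess f-\kappa^2\,\de_{\nabla f}\Hess f .
\]
So the metric is negative if $\kappa$ and $\kappa'$ are small, which places no restriction on $\int\kappa$.

Put $\rho(s)=\exp(-\int_{s_0}^s\kappa)$ and replace the tail by $\{y\in\rho(s)K\}$. Near this set, in the coordinate $\tilde y=y/\rho$, the metric is $ds^2+e^{-2s}\rho^2|d\tilde y|^2$. Affine hyperplanes in $\tilde y$ give totally geodesic hypersurfaces, so the new spike is convex.

\smallskip
\emph{Merging two spikes.} Suppose that the system has at least two spikes. Choose a vertical line $L_i$ through the interior of each tail, so that the constant values $z_i$ of $z$ on these lines are distinct. This is where we need $n\geq4$. Number the spikes so that $z_1,z_2$ is a closest pair. The segment $[z_1,z_2]$ contains no other $z_i$.

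Let $\delta>0$ be small. The implied constants below depend only on $\Gamma$ and the $z_i$. Thin each tail until, at each of its points, $w$ has relative error at most $\delta$ from its value at the point of $L_i$ with the same $s$.

For $i=1,2$, let $\xi_i$ be the center of the $i$th tail, and let $p_i\in L_i$ be the point with $w(p_i)=\lambda(z_i,1)$. Let $\Pi_i$ be the hyperplane orthogonal to $L_i$ at $p_i$. Take $\lambda$ so small that, at the heights $O(\lambda)$ occurring below, the metric is hyperbolic and the spikes consist of their tails. Cut the closed $\eta$-neighborhood of the $i$th spike along $\Pi_i$. Let $C_i'$ be the part away from $\xi_i$, and let $F_i\subset\Pi_i$ be its face. For $\lambda$ small, and then $\eta$ small,
\begin{equation}\label{face}
\operatorname{diam}F_i\leq\delta,\qquad w=\lambda\big((z_i,1)+O(\delta)\big)\ \text{ on }F_i .
\end{equation}
Moreover $C_1'$, $C_2'$ and the remaining spikes project injectively and disjointly. This follows from compactness and the room left around $O$.

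The distance to a tail has negative derivative along vertical rays outside it. So $\xi_i$ has a neighborhood $W_i$ in $\overline{\HH}{}^n$ which lies beyond $\Pi_i$, and inside the tangent half-spaces of the $\eta$-neighborhood at all points of $\de F_i$.

Let $\gamma_i$ be the conjugate of a generator with attracting fixed point $\xi_i$. After translating the second spike we may assume that $\gamma_1$ and $\gamma_2$ have different axes, and hence four distinct fixed points. Fix a future null vector $\xi$ representing $\xi_1$. Now move the $i$th spike, with all its data, by $\gamma_i^{-k_i}$. As $k_i\to\infty$, the face $F_i$ tends to the repelling point of $\gamma_i$, and $W_i$ exhausts the complement of that point. So for large $k_1,k_2$,
\begin{equation}\label{see}
F_2\cup\{\xi\}\subset W_1,\qquad F_1\cup\{\xi\}\subset W_2 .
\end{equation}
The numbers $G_i=-\langle p_i,\xi\rangle$ tend to infinity with $k_i$, and $G_1$ does so in geometric progression. We can therefore also arrange that $G_1/G_2$ and $G_2/G_1$ are $O(1)$.

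Let $J$ be the hyperbolic convex hull of $F_1\cup F_2\cup\{\xi\}$. It lies over $\inte S_0$, and is the union of a compact set and a tail centered at $\xi$. Its points have the form $P=aq_1+bq_2+c\xi$, with $q_i\in F_i$, $a,b,c\geq0$ and $0<a+b\leq1$. By \eqref{face},
\begin{equation}\label{wP}
w(P)=\lambda\big(a(z_1,1)+b(z_2,1)+O(\delta)(a+b)\big).
\end{equation}
So $J$ has height $O(\lambda)$, and on it $z$ is within $O(\delta)$ of $[z_1,z_2]$. Hence its image misses the remaining spikes.

We replace the two spikes by $C'=C_1'\cup J\cup C_2'$. Near $F_i$, a segment from $C_i'$ to $J$ lies in all the tangent half-spaces above, by \eqref{see}. It therefore crosses $\Pi_i$ inside $F_i$. So $C'$ is locally convex, and hence convex.

It remains to see that $C'$ projects injectively. The reason is that the $\Gamma$-invariant function $w$ nearly determines a point of $J$:
\begin{equation}\label{stable}
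P,P'\in J,\quad|w(P)-w(P')|=O(\delta)|w(P)|\quad\Longrightarrow\quad\cosh d(P,P')=1+O(\delta).
\end{equation}
To prove this, put $\hat P=ap_1+bp_2+c\xi$, and use primes for the data of $P'$. Since $d(p_i,q_i)\leq\delta$, we have $\langle q_i,v\rangle=(1+O(\delta))\langle p_i,v\rangle$ for every future causal vector $v$. All these products have the same sign. So replacing $P,P'$ by $\hat P,\hat P'$ changes their inner products by factors $1+O(\delta)$, and it suffices to bound $\langle\hat P-\hat P',\hat P-\hat P'\rangle$ above by $O(\delta)$. With $G=-\langle p_1,p_2\rangle$, this quantity is at most
\[
2G|a-a'||b-b'|+2|c-c'|\big(G_1|a-a'|+G_2|b-b'|\big).
\]
The vectors $(z_1,1)$ and $(z_2,1)$ are independent, so \eqref{wP} gives $|a-a'|+|b-b'|=O(\delta)(a+b)$. From $-\langle\hat P,\hat P\rangle\leq2$ we get $Gab\leq1$ and $c(G_1a+G_2b)\leq1$, and likewise with primes. Say $a\geq b$. Then $a'\geq a/2$, and the first term is $O(\delta)\,Ga(b+b')=O(\delta)$. As $G_1$ and $G_2$ are comparable, the second is $O(\delta)(c+c')G_1(a+b)=O(\delta)$. This proves \eqref{stable}.

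Suppose that $P\in J$ and $P'\in C'$ have the same image in $Y$, so that $w(P)=w(P')$. If $P'\in J$, then $d(P,P')=O(\sqrt\delta)$ by \eqref{stable}. If $P'\in C_i'$, then $P'$ has height $O(\lambda)$ and lies along the tail, before $\Pi_i$. Since $w_*(P')\leq\lambda(1+O(\delta))$, it follows that $d(P',p_i)=O(\delta)$ and $|w(P')-w(p_i)|=O(\delta\lambda)$. Applying \eqref{stable} to $p_i$ and $P$ again gives $d(P,P')=O(\sqrt\delta)$. For small $\delta$ this is less than the least translation length in $\Gamma$, so $P=P'$.

Thus we have a system with one spike fewer. Repeat until a single spike remains, keeping the sum of the numbers $\eta$ small. Cut off its tail by a hyperplane, and translate it so that its horoball is concentric with $O$.
\end{proof}

\subsection*{Assembling the metric}
We prove Theorem \ref{main} and its relative version together, allowing $M_0=\varnothing$.

\smallskip
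\emph{Step 1: the handlebody.} Off $S$, the metric of $Y$ is
\begin{equation}\label{polar}
dr^2+\cosh^2r\,g_S+\sinh^2r\,g_{S^{n-3}} .
\end{equation}
The functions $(x_1/x_0,x_2/x_0,z)$ are local coordinates on $S\times S^{n-3}$. Let $\varphi\colon S\times S^{n-3}\to[0,1]$ be a smooth function, supported very near their origin and equal to $1$ on a closed disc $\Delta$. For $\beta>0$ and $0\leq\theta<1$, put
\[
V_\theta=\{\coth r\geq1+\beta(1-\theta\varphi)\}\subset S_0\times\R^{n-2}.
\]
Thus $V_0=\{r\leq r_0\}\cong S_0\times D^{n-2}$, where $\coth r_0=1+\beta$, and $V_\theta$ is $V_0$ with a bulge.

In the chart, $\coth^2r=(x_0^2-x_1^2-x_2^2)/(1+|z|^2)$. So over $|x'|\leq2$ the set $V_\theta$ is given by $x_0\geq F_\theta(x')$, where $F_\theta\to\sqrt{1+|x'|^2}$ in $C^1$ as $\beta\to0$, uniformly in $\theta$. Fix $\beta$ so small that $|dF_\theta|<1$, that the bulge lies in $|x'|<1$, and that $r_0>1$. We also require the closure of $C_0\setminus O$, on which the height is bounded, to project into $\inte V_0$.

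\smallskip
\emph{Step 2: placing it in $M$.} Put $V=V_0\setminus\inte O$. The set $O\cap V_0$ is compact and convex, so there is a smooth closed ball $B\subset O$ which agrees with $O$ near $V_0$. Embed $Y=S\times\R^{n-2}$ smoothly in $S^n$. Then $V$ lies in the ball $S^n\setminus\inte B$, and meets its boundary within a horospherical disc $E$. It does not separate this ball, because $V_0\cup B$ has the homotopy type of a graph. Taking the boundary connected sum of this ball with $M$, away from $E$, we get $V\subset M\setminus M_0$ with $M\setminus(V\cup M_0)$ connected.

Choose a metric $\gamma$ on $\de M$ which is flat on some disc. Scale it up until that disc contains an isometric copy of $E$ and $dv^2+e^{2v}\gamma$ is negative for $v\geq0$. By the disc theorem we may assume that the copy is $E$ itself. Use the metric $dv^2+e^{2v}\gamma$ on a thin collar of $\de M$, chosen to extend the horospherical collar near $V$.

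\smallskip
\emph{Step 3: the complement.} We use the relative form of Gromov's theorem \cite{Gr}, \cite[Theorem 7.2.4]{EM}. It says that an open, diffeomorphism-invariant differential relation on an open manifold satisfies the $h$-principle relative to a closed subset, provided that every component of the complement of that subset has an exit to infinity. Negativity is such a relation. Its formal solutions always extend, because metrics and negative algebraic curvature tensors both form convex sets.

Let $P\subset V$ be the region $r_0-1<r\leq r_0$ over $\inte\Delta$, and let $q$ be an interior point of $P$. Apply the theorem to $\inte M\setminus\{q\}$, relative to the union of $V\setminus P$, $M_0$ and the collar. We get a negative metric $g'$ on $M\setminus\{q\}$ which agrees with the given metrics near these three sets.

\smallskip
\emph{Step 4: gluing.} Identify $\de V_\theta$ with $\de V_0$ along the $r$-lines. Let $\gamma_\theta$ be the metric induced on $\de V_\theta$ by the hyperbolic metric $g_0$, and let $\gamma'$ be the metric induced on $\de V_0\setminus O$ by $g'$. Outside $\Delta$ we have $\gamma'=\gamma_0$. By \eqref{polar}, $\gamma_\theta\geq\gamma_0$, and $\gamma_\theta\to\infty$ on $\Delta$ as $\theta\to1$. Fix $\theta$ so that $\gamma_\theta-\gamma'\geq0$. This difference is supported in $\supp\varphi$.

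Let $\eps$ be given by Lemma \ref{wall}, for $F=F_\theta$ and $g_0$. Use Lemma \ref{nash} to move $\de V$ inside $(M\setminus\{q\},g')$, near $\supp\varphi$ and away from $M_0$, so that its induced metric becomes very close to $\gamma_\theta$. Remove the moved copy of $V$ and glue in $V_\theta\setminus\inte O$, matching the Fermi coordinates of $g'$ and $g_0$. The result is diffeomorphic to $M$ relative to $M_0$, and we call it $M$ again.

For small $\tau$, the Fermi coordinates identify $U_\tau\subset Y$ with a subset of $M$. They turn $g'$ into a metric $g_1$ satisfying the hypotheses of Lemma \ref{wall}. That lemma gives a smooth metric $g$ on $M$, negative outside the interiors of finitely many disjoint needles. The needles embed in $Y$ because they lie in $\cR$. They stay in the interior of $V_\theta\cup U_\tau$, because along them $t$ increases while $|x'|\leq2$, and the height decreases throughout.

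\smallskip
\emph{Step 5: removing the needles.} Apply Lemma \ref{join} with $\eta_0$ small. Its change of metric takes place inside $V_\theta$, away from $U_\tau$ and $O$, so we make the same change to $g$. The horoball in $C$ is the $\eta$-neighborhood of $O$, for some $\eta>0$. Let $\cH\subset M$ be the union of the image of $C\setminus\inte O$ and the collar $\{v\leq\eta\}$.

The set $\cH$ is compact and contains the needles in its interior. So $g$ is negative near $M\setminus\inte\cH$. Moreover $\cH$ is locally convex along its frontier. Near $\supp(g-g_0)\cap U_\tau$ this follows from Lemma \ref{wall}(4), since the frontier there is $C^2$-close to the boundaries of the needles. Elsewhere it follows from the convexity of $C$ and the form of the collar metric.

In the admissible metric, let $X$ be the unit vector field pointing along the shortest geodesics to $O$. It is smooth outside $O$, and near $\de O$ it equals $-\de_v$. Since $O\subset\inte C$, it points into the interior of the tangent cone of $C$ at every point of $\de C$. Together with $-\de_v$ on the collar, it defines a vector field near $\cH$, all of whose trajectories in $\cH$ reach $\de M$.

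Let $d$ be the $g$-distance to $\cH$. For small $\rho$, the function $d$ is $C^1$ on $\{0<d<2\rho\}$, and there $Xd$ is bounded above by a negative constant. Also $d^2$ is strictly convex there. Indeed, at a nearest point of $\cH$, the image of a supporting hyperplane under the exponential map is a supporting hypersurface whose second fundamental form vanishes at that point. The squared distance to this hypersurface supports $d^2$ from below, and has a locally uniform positive lower bound on its Hessian by Riccati comparison.

By the theorem of Greene and Wu \cite{GW}, a continuous strictly convex function is a uniform limit of smooth functions with positive definite Hessian. Let $f$ be such an approximation to $d^2$. By convexity, $f$ is also $C^1$-close to $d^2$ near $\{d=\rho\}$. So $\Sigma=\{f=\rho^2\}$ is a smooth closed hypersurface, strictly convex towards $\cH$ and transverse to $X$. The flow of $X$ shows that the region between $\de M$ and $\Sigma$ is a collar. Removing it leaves a manifold diffeomorphic to $M$ relative to $M_0$, with a negative metric and concave boundary. \qed

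\section{Flexibility and its limits}\label{last}

\subsection{Two examples}
Apply Theorem \ref{main} to a closed connected manifold with an open ball removed, and extend the metric over the ball. Thus every closed connected manifold of dimension $\geq4$ has a metric which is negative outside a single ball with strictly convex boundary.

For a second example, let $\Sigma$ be a closed orientable hyperbolic surface. Give $\Sigma\times D^{n-2}$ the hyperbolic metric of the form \eqref{polar}, and embed it in the interior of $B^n$. Its complement is connected. By the relative version, for $n\geq4$ the $n$-ball has a negative metric with concave boundary which contains $\Sigma$ as a totally geodesic surface.

\subsection{Two obstructions}
The following standard gluing argument shows that some rigidity survives.

\begin{proposition}
Let $n\geq3$, and let $g$ be a negatively curved metric on $B^n$ with concave boundary. Then $g$ does not have constant curvature on any neighborhood of $\de B^n$.
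\end{proposition}

\begin{proof}
Otherwise a collar of the boundary, being simply connected, immerses isometrically in a rescaled $\HH^n$. The boundary becomes a closed hypersurface with definite second fundamental form. Such a hypersurface is embedded and bounds a convex ball \cite{dCW}. By concavity, the collar maps to the outside of this ball. Gluing the ball to $B^n$ gives a closed simply connected manifold of negative curvature, contradicting the Cartan--Hadamard theorem.
\end{proof}

So the curvature in Theorem \ref{main} cannot always be made constant, and the relative version fails if $M_0$ is allowed to be a concave collar of $\de M$.

Our construction gives no control on pinching, because the curvature near the rods is of order $\eps\ell^{-2}$. We do not know whether $B^n$ has metrics with concave boundary whose sectional curvatures are arbitrarily close to $-1$.

\end{document}
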